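\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HC}{\mathbf{H}_{\mathbb{C}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Reflection lattices in every dimension]{Picard modular groups generated by reflections in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $n\geq2$, the Picard modular group $PU(n,1;\OO_7)$ is generated by $n+2$ explicit complex reflections of order two, and also by five explicit transformations. Thus complex hyperbolic space of every dimension admits a lattice generated by complex reflections, in contrast with real hyperbolic space. We also obtain a lattice generated by real reflections in every dimension.
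\end{abstract}

\maketitle

\section{Introduction}

Let $\OO_d$ be the ring of integers of the imaginary quadratic field $\Q(\sqrt{-d})$. The \emph{Picard modular groups} $PU(n,1;\OO_d)$ are the most basic lattices acting on complex hyperbolic space $\HC^n$. They are the complex counterparts of the groups $PO(n,1;\Z)$, which for small $n$ are generated by reflections. In real hyperbolic geometry, generation by reflections is confined to low dimensions. Vinberg \cite{Vi} showed that there are no cocompact reflection groups in dimension $30$ or more, and Prokhorov \cite{Pr} showed that there are none of finite covolume in dimension $996$ or more. Whether complex hyperbolic reflection groups obey a similar bound has been an open problem. Mark, Paupert and Polletta \cite{MPP} list the existence, for all $n\geq 2$, of lattices generated by real or complex reflections among the major open questions on the subject.

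Deligne and Mostow (\cite{DM}, \cite{Mo}) constructed lattices generated by complex reflections for $n\leq9$. Allcock (\cite{Al1}, \cite{Al2}) found further examples, including one with $n=13$. Among the Picard modular groups with $n=2$, the cases $d=3$ and $d=1$ were worked out in \cite{FP} and \cite{FFP}. Zhao \cite{Zh} obtained five generators for each of $d=2,7,11$ by covering a fundamental domain for the stabiliser of infinity with isometric spheres, and refinements of this method have led to presentations (\cite{MP}, \cite{DX}). Generation of these groups by real and by complex reflections was studied in \cite{PW} and \cite{MPP}, and generators for $PU(3,1;\OO_3)$ were found in \cite{XWJ}. Explicit coverings are not practical for large $n$, since the covolume grows faster than exponentially with $n$, see \cite{ES}.

In this paper we show that there is no bound on the dimension. For every $n\geq2$ the group $PU(n,1;\OO_7)$ is generated by $n+2$ complex reflections. It is also generated by four of these reflections and one cyclic permutation of coordinates, and its extension by complex conjugation is generated by real reflections. The precise statements are in Section 4. All of them follow from one fact: any two integral vectors of norm one can be joined by a chain of such vectors, each orthogonal to the next.

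We prove this fact by induction on $n$, without constructing a fundamental domain. The case $n=2$ comes from Zhao's theorem, the case $n=3$ from a Lefschetz theorem, and the inductive step from a descent at the prime $2$. Several of the ingredients have a history elsewhere. Complexes of orthogonal unit vectors were used by Vogtmann \cite{Vo} for homological stability. The use of curves with positive normal bundle to control fundamental groups goes back to Nori \cite{No}, and Chinburg and Stover \cite{CS} applied it to geodesic curves on arithmetic surfaces. Our descent combines Kneser's construction of neighbouring lattices \cite{Kn} with a pairing of coordinates like the one used by Giles and Selinger \cite{GS} to reduce denominators in unitary matrices.

\section{Complex hyperbolic space}

\subsection{The projective model}

We first fix notation; a general reference is \cite{Go}. For $n\geq1$ let $\C^{n,1}$ be the complex vector space with basis $p,e_1,\dots,e_{n-1},q$ and the Hermitian form, linear in the first variable, given by
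$$\ip pq=\ip qp=1,\qquad \ip{e_i}{e_i}=1,$$
all other products of basis vectors being zero. It has signature $(n,1)$. We call $\ip zz$ the \emph{norm} of $z$. The space $\HC^n$ consists of the lines spanned by vectors of negative norm, and $PU(n,1)$ is its group of holomorphic isometries. The line spanned by $p$ is the boundary point $\infty$.

\subsection{Reflections}

A vector $r$ of positive norm determines the \emph{complex reflection} of order two
$$s_r(z)=z-2\frac{\ip zr}{\ip rr}\,r .$$
Its fixed set in $\HC^n$ is the \emph{mirror} $Y_r$, the copy of $\HC^{n-1}$ formed by the negative lines orthogonal to $r$. Two mirrors $Y_r$ and $Y_{r'}$ meet if and only if $r$ and $r'$ span a positive definite subspace. A \emph{real reflection} is an antiholomorphic isometry of order two; its fixed set is a copy of real hyperbolic $n$-space.

\subsection{Volumes and hyperplane sections}\label{sec-vol}

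Let $\LL$ be the tautological line bundle on $\HC^n$, and let $\Omega$ be the Chern form of its invariant metric. This is a K\"ahler form, and it restricts to the corresponding form on every complex totally geodesic subspace. For a finite volume quotient $Z$ of $\HC^m$ we put $\vol(Z)=\int_Z\Omega^m$. With this normalisation the orbifold Euler characteristic is
\begin{equation}\label{eq-chi}\chi(Z)=(-1)^m(m+1)\vol(Z).\end{equation}

We shall use the following standard results in Section \ref{sec-three}.

\smallskip
(A) Let $X$ be the quotient of $\HC^n$ by a neat arithmetic subgroup of $U(n,1)$. For a suitable $k>0$, sections of $\LL^k$ embed $X$ in a projective space, and the closure of $X$ is a projective variety obtained by adding finitely many points, the cusps \cite{BB}. If $Z\subset X$ is a closed complex totally geodesic submanifold of finite volume and dimension $m\geq1$, then its closure is a projective variety of degree $k^m\vol(Z)$, see \cite[\S\S1, 3]{Mu}.

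\smallskip
(B) Let $X\subset\mathbb{P}^N$ be a smooth irreducible quasi-projective variety of dimension at least two. A general hyperplane section $S$ of $X$ is smooth and irreducible, and $\pi_1(S)\to\pi_1(X)$ is onto \cite[Theorem 1.1]{FL}.

\smallskip
(C) Let $S$ be a smooth irreducible projective variety and $h:S\to\mathbb{P}^N$ a morphism whose image has dimension at least two. For every hyperplane $\Pi$, the set $h^{-1}(\Pi)$ is connected and $\pi_1(h^{-1}(\Pi))\to\pi_1(S)$ is onto \cite[Theorem 2.1]{FL}.

\section{On the structure of the unimodular lattice}

In this section we collect the arithmetic facts that we need. From now on
$$K=\Q(\sqrt{-7}),\qquad \omega=\frac{1+i\sqrt7}{2},\qquad \OO=\OO_7=\Z[\omega].$$
The ring $\OO$ is Euclidean and its units are $\pm1$. We have $\omega+\bar\omega=1$ and $\omega\bar\omega=2$. Hence $\omega$ and $\bar\omega$ are coprime, $\OO/\omega^j\OO\cong\Z/2^j\Z$, and $\bar\omega\equiv1\pmod\omega$.

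A \emph{Hermitian lattice} is a free $\OO$-module of finite rank with an $\OO$-valued Hermitian form. It is \emph{unimodular} if its Gram determinant is $\pm1$. A \emph{unit vector} is a lattice vector of norm $1$, and a nonzero lattice vector $w$ is \emph{primitive} if $Kw$ meets the lattice in $\OO w$. Let $L_n$ be the $\OO$-span of $p,e_1,\dots,e_{n-1},q$, and let $G_n$ be its unitary group. The Picard modular group is
$$\Gamma_n=PU(n,1;\OO_7)=G_n/\{\pm I\}.$$
It is a non-uniform arithmetic lattice in $PU(n,1)$. For $n\geq2$ we regard $G_{n-1}$ as the stabiliser of $e_{n-1}$ in $G_n$.

\subsection{Unit vectors and frames}

The first lemma is well known.

\begin{lemma}\label{lem-diag}
A unimodular Hermitian lattice $B$ of signature $(m,1)$ has an orthogonal basis $f_0,f_1,\dots,f_m$ with norms $-1,1,\dots,1$. In particular $B\cong L_m$ if $m\geq1$.
\end{lemma}

\begin{proof}
This is clear for $m=0$. If $m\geq1$, then $B$ contains a primitive vector $x$ of norm zero. Indeed, for $m=1$ the determinant is $-1$, so the form is equivalent over $K$ to $a|z_1|^2-a^{-1}|z_2|^2$ with $a\in\Q$. For $m\geq2$ the norm is an indefinite rational quadratic form in at least six variables, and Meyer's theorem applies. Choose $y\in B$ with $\ip xy=1$. For $c\in\Z$ the vector $y+c\omega x$ has norm $\ip yy+c$, so $B$ contains a unit vector. This vector splits off, its complement is unimodular of signature $(m-1,1)$, and we conclude by induction.
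\end{proof}

A \emph{frame} of such a lattice $B$ is a set of $m$ pairwise orthogonal unit vectors. A frame, together with a vector $f_0$ of norm $-1$ which is unique up to sign, forms an orthogonal basis. By Lemma \ref{lem-diag}, every set of pairwise orthogonal unit vectors extends to a frame, and $G_m$ is transitive on the unit vectors of $L_m$. Two frames are \emph{adjacent} if they have at least $m-1$ vectors in common.

\begin{definition}
For a Hermitian lattice $A$, let $\GG(A)$ be the graph whose vertices are the unit vectors of $A$, two of them being joined by an edge when they are orthogonal.
\end{definition}

\begin{lemma}\label{lem-frames}
Suppose that $\GG(L_k)$ is connected for $2\leq k\leq m$. Then any two frames of $L_m$ are joined by a chain of frames in which consecutive ones are adjacent.
\end{lemma}

\begin{proof}
For $m=1$ any two frames are adjacent. Let $m\geq2$. The orthogonal complement of a unit vector $e$ is isometric to $L_{m-1}$, so by induction all frames containing $e$ are joined to each other. If $e$ and $e'$ are orthogonal unit vectors, some frame contains both. The result now follows from the connectedness of $\GG(L_m)$.
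\end{proof}

\begin{lemma}\label{lem-mod}
For $m=1,2$, every nonzero class of $L_m/\omega L_m\cong\F_2^{m+1}$ contains a unit vector. In particular, the kernel of any $\OO$-linear map $L_1\to\OO/\omega\OO$ contains a unit vector.
\end{lemma}

\begin{proof}
Take a basis as in Lemma \ref{lem-diag}. For $i\geq1$ the unit vectors $f_i$, $f_0+\omega f_i$ and $f_0+\bar\omega f_i$ represent the classes of $f_i$, $f_0$ and $f_0+f_i$. For $m=2$ the two remaining classes are represented by the unit vectors $f_0+f_1+f_2$ and $\omega f_0+\bar\omega f_1+f_2$.
\end{proof}

\subsection{Vectors whose norm is a power of two}

We say that $w\in L_n$ has \emph{level} $j\geq0$ if $w$ is primitive and $\ip ww=2^j$. We write $w^\perp$ for its orthogonal complement in $L_n$. For $j>0$ this complement is not unimodular, but it lies in a unimodular lattice with cyclic quotient.

\begin{lemma}\label{lem-over}
Let $w\in L_n$ have level $j$. There are a unimodular Hermitian lattice $B\supset w^\perp$ of signature $(n-1,1)$ and an $\OO$-linear map $\varphi:B\to\OO/\omega^j\OO$ whose kernel is $w^\perp$.
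\end{lemma}

\begin{proof}
For $x\in L_n$ let $x'=x-2^{-j}\ip xw w$, which is orthogonal to $w$. Put
$$B=\{x':x\in L_n,\ \ip xw\in\bar\omega^j\OO\},\qquad \varphi(x')=\bar\omega^{-j}\ip xw\bmod\omega^j .$$
Since $w$ is primitive, $x'$ determines $x$ modulo $\OO w$, so $\varphi$ is well defined. Its kernel is $w^\perp$. The form is $\OO$-valued on $B$, because
$$\ip{x'}{y'}=\ip xy-2^{-j}\ip xw\overline{\ip yw}.$$

The map $x\mapsto\ip xw$ sends $L_n$ onto $\OO$, as $w$ is primitive and $L_n$ is unimodular. Therefore $w^\perp\oplus\OO w$ has index $4^j$ in $L_n$, and $w^\perp$ has index $2^j$ in $B$. Passing to a sublattice of finite index multiplies the Gram determinant by the index. Hence $w^\perp$ has determinant $-2^j$ and $B$ has determinant $-1$.
\end{proof}

The next lemma uses the following consequence of the Hasse--Minkowski theorem and strong approximation \cite[104:3]{OM}. \emph{Let $Q$ be a nondegenerate integral quadratic form in at least four variables which represents $1$ over $\mathbb{R}$ and over $\Z_\ell$ for every prime $\ell$. If $Q$ is indefinite, it represents $1$ over $\Z$. If $Q$ is isotropic over $\Q_2$, it represents $1$ over $\Z[1/2]$.}

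\begin{lemma}\label{lem-sa}
Let $n\geq4$ and let $u,v\in L_n$, where $\ip uu=2^i$ for some $i\geq0$.

{\rm(i)} For some $j\geq0$ there is a vector of level $j$ orthogonal to $u$ and $v$.

{\rm(ii)} If $u$ and $v$ span a positive definite subspace, then there is a unit vector orthogonal to $u$ and $v$.
\end{lemma}

\begin{proof}
Put $N=L_n\cap(Ku+Kv)$ and $M=u^\perp\cap v^\perp$. Both are direct summands of the module $L_n$, and $M$ has rank $r\geq n-1\geq3$. In particular the norm takes positive values on $M$. We show that it represents $1$ on $M\otimes\Z_\ell$ for every prime $\ell$.

Let $\ell\neq7$, and suppose that $\ell$ divides the norm of every vector of $M$. Then $\ell$ divides the trace of $c\ip xy$ for all $c\in\OO$ and $x,y\in M$. Since $\ell$ is unramified in $K$, this gives $\ip xy\in\ell\OO$. So $M/\ell M$ lies in its own orthogonal complement in $L_n/\ell L_n$, and counting elements gives $2r\leq n+1$. This is impossible for $n\geq4$. Hence some $x\in M$ has norm prime to $\ell$. Every unit of $\Z_\ell$ is a norm from $\OO\otimes\Z_\ell$, so a multiple of $x$ in $M\otimes\Z_\ell$ has norm $1$.

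For $\ell=7$, reduction modulo $i\sqrt7$ turns $L_n$ into a nondegenerate symmetric bilinear space over $\F_7$, in which the images $\bar M$ and $\bar N$ are the orthogonal complements of each other. The radical of $\bar M$ is $\bar M\cap\bar N$. It does not contain the image of $u$, so it has dimension at most one. The form on $\bar M$ therefore has rank at least two, and so it represents $1$. An integer congruent to $1$ modulo $7$ is the square of a unit of $\Z_7$, so the norm represents $1$ on $M\otimes\Z_7$.

The radical of $M$ is totally isotropic and so has rank at most one. The norm induces a nondegenerate quadratic form $Q$, in at least $2(r-1)\geq4$ variables, on the quotient of $M$ by its radical. This form is isotropic over $\Q_2$, since $K\otimes\Q_2\cong\Q_2\times\Q_2$ has nonzero elements of norm zero. Thus $Q$ represents $1$ over $\Z[1/2]$, and $M$ contains a vector $y$ whose norm is a power of $4$. Write $y=cw$ with $c\in\OO$ and $w$ primitive. The norm of $w$ is a positive divisor of the norm of $y$, which proves (i). In case (ii) the form $Q$ is indefinite, so it represents $1$ over $\Z$.
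\end{proof}

\section{The method and the results}

In this section we state the results and reduce them to the connectedness of the graph $\GG(L_n)$.

A reflection in a vector of $L_n$ of norm $1$ or $2$ belongs to $G_n$. Consider the four reflections
$$S_0=s_{p+q},\qquad S_1=s_{e_1},\qquad S_2=s_{p-\omega e_1},\qquad S_3=s_{p-\bar\omega e_1}.$$
They fix $e_2,\dots,e_{n-1}$, and their matrices in the basis $p,e_1,q$ of $L_2$ are
$$S_0=\begin{bmatrix}0&0&-1\\0&1&0\\-1&0&0\end{bmatrix},\qquad
S_1=\begin{bmatrix}1&0&0\\0&-1&0\\0&0&1\end{bmatrix},$$
$$S_2=\begin{bmatrix}1&\bar\omega&-1\\0&-1&\omega\\0&0&1\end{bmatrix},\qquad
S_3=\begin{bmatrix}1&\omega&-1\\0&-1&\bar\omega\\0&0&1\end{bmatrix}.$$
Zhao \cite[Section 4]{Zh} proved that $\Gamma_2$ is generated by five elements, there called $I_0,R^{(7)}_1,R^{(7)}_2,R^{(7)}_3,T^{(7)}$. In our notation these are $I_0=-S_0$, $R_1^{(7)}=S_1$, $R^{(7)}_3=S_2$,
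$$R_2^{(7)}=\begin{bmatrix}1&1&-\bar\omega\\0&-1&1\\0&0&1\end{bmatrix}=S_2S_1S_3,\qquad T^{(7)}=\bigl(R_2^{(7)}\bigr)^2 .$$
Zhao's theorem therefore says that
\begin{equation}\label{eq-zhao}G_2=\langle -I,S_0,S_1,S_2,S_3\rangle .\end{equation}
In higher dimensions it turns out that only permutations of the coordinates have to be added.

\begin{theorem}\label{thm-complex}
For every $n\geq2$, the group $PU(n,1;\OO_7)$ is generated by the $n+2$ complex reflections of order two in the vectors
$$p+q,\qquad e_1,\qquad p-\omega e_1,\qquad p-\bar\omega e_1,\qquad e_i-e_{i+1}\quad(1\leq i\leq n-2).$$
\end{theorem}

\begin{theorem}\label{thm-five}
For every $n\geq2$, the group $PU(n,1;\OO_7)$ is generated by $S_0,S_1,S_2,S_3$ and the map $P$ which fixes $p$ and $q$ and permutes $e_1,\dots,e_{n-1}$ cyclically. In particular, it is generated by the stabiliser of $\infty$ and the involution $S_0$.
\end{theorem}

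\begin{theorem}\label{thm-real}
Let $\sigma$ be complex conjugation of the coordinates. For every $n\geq2$, the lattice $PU(n,1;\OO_7)\rtimes\langle\sigma\rangle$ in the isometry group of $\HC^n$ is generated by real reflections.
\end{theorem}

All three are consequences of the next theorem, which is proved in Section 5. Geometrically, it says that the union of the mirrors of the unit vectors is a connected subset of $\HC^n$.

\begin{theorem}\label{thm-conn}
The graph $\GG(L_n)$ is connected for every $n\geq2$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm-complex}]
Let $W\subset G_n$ be generated by $-I$ and the given reflections. The reflection in $e_i-e_{i+1}$ interchanges $e_i$ and $e_{i+1}$, so $W$ contains every $s_{e_i}$. Hence it contains $-s_{e_2}\cdots s_{e_{n-1}}$, which is the element $-I$ of $G_2$. By (\ref{eq-zhao}) we get $G_2\subset W$.

Suppose that $G_{m-1}\subset W$, where $3\leq m\leq n$, and put $H=W\cap G_m$. The group $G_{m-1}$ is the stabiliser of the vertex $e_{m-1}$ of $\GG(L_m)$, and it is transitive on the neighbours of that vertex. Also $H$ contains a reflection sending $e_{m-1}$ to its neighbour $e_{m-2}$. Thus the $H$-orbit of $e_{m-1}$ contains all neighbours of each of its elements, and by Theorem \ref{thm-conn} it contains every vertex. So $H$ is transitive on the vertices and contains the full stabiliser of one of them, which gives $H=G_m$. By induction $W=G_n$.
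\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-five}]
The subgroup of $G_n$ generated by $-I$, $P$ and $S_0,\dots,S_3$ contains every $s_{e_i}$, and so it contains $G_2$ as before. The unit vector $f=\omega p+q$ is orthogonal to each $e_i$ and is fixed by $P$. Conjugating $s_{f-e_1}\in G_2$ by powers of $P$ gives all the reflections $s_{f-e_i}$. These generate the group of permutations of the frame $\{f,e_1,\dots,e_{n-1}\}$, which contains the reflections in $e_i-e_{i+1}$. Now apply Theorem \ref{thm-complex}. The last assertion holds because $S_1,S_2,S_3$ and $P$ fix $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-real}]
Let $r$ be one of the vectors in Theorem \ref{thm-complex}. We claim that $L_n$ has an antiunitary involution $\sigma_r$ fixing $r$. If $r$ has real coordinates, take $\sigma_r=\sigma$. Otherwise $\ip rr=2$ and $\ip rf=1$ for $f=\omega p+q$, so $f$ and $r-f$ are orthogonal unit vectors. Extend them to an orthogonal basis of $L_n$, and let $\sigma_r$ be complex conjugation of the coordinates in that basis. This proves the claim.

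We have $\sigma\sigma_r\in G_n$, and $\sigma_r$ commutes with $s_r$. Hence $\sigma_r$ and $\sigma_rs_r$ are real reflections in $\Gamma_n\rtimes\langle\sigma\rangle$ whose product is $s_r$. By Theorem \ref{thm-complex}, these real reflections and $\sigma$ generate the group.
\end{proof}

\begin{remark}
Any $n$ complex reflections fix a common nonzero vector of $\C^{n,1}$, so at least $n+1$ are needed to generate a lattice. The choice $d=7$ matters in two places below. The descent in Section \ref{sec-high} uses the factorisation $2=\omega\bar\omega$, and its starting point rests on the numerical inequality (\ref{eq-pos}). We make no claim about other values of $d$, or about cocompact lattices.
\end{remark}

\section{The connectedness of the graph}

We now prove Theorem \ref{thm-conn}, treating $n=2$, $n=3$ and $n\geq4$ in turn.

\subsection{The case $n=2$}

\begin{proposition}\label{prop-two}
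The graph $\GG(L_2)$ is connected.
\end{proposition}

\begin{proof}
The group $G_2$ is transitive on the vertices. So it is enough to check that each generator in (\ref{eq-zhao}) preserves the component of $e_1$. The elements $-I$, $S_0$ and $S_1$ send $e_1$ to $\pm e_1$, and both of these vertices are joined to $\omega p+q$. In the sequence of unit vectors
$$e_1,\qquad \omega p+q,\qquad -\bar\omega p+\omega e_1+q,\qquad \bar\omega p-e_1=S_2(e_1),$$
each is orthogonal to the next. The complex conjugate sequence joins $e_1$ to $S_3(e_1)$.
\end{proof}

\subsection{The case $n=3$}\label{sec-three}

For the induction we need to treat certain sublattices of index two as well as $L_3$ itself. We shall see that, in a quotient of $\HC^3$, the intersections of a mirror with the other mirrors outweigh the negativity of its normal bundle. This requires two volumes.

\begin{lemma}\label{lem-vol}
We have $\vol(\Gamma_1\backslash\HC^1)=1/3$ and $\vol(\Gamma_2\backslash\HC^2)=1/21$.
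\end{lemma}

\begin{proof}
The elements of determinant one in $G_1$ are the matrices
$$\begin{bmatrix}a&bi\sqrt7\\ci\sqrt7&d\end{bmatrix},\qquad a,b,c,d\in\Z,\quad ad+7bc=1 .$$
They form a subgroup of index two which contains $-I$. It is conjugate, by a diagonal matrix, to the congruence subgroup $\Gamma_0(7)$, which has index $8$ in $SL_2(\Z)$. Hence $\Gamma_1\backslash\HC^1$ has orbifold Euler characteristic $\frac12\cdot8\cdot(-\frac16)=-\frac23$.

In $G_2$ the element $-I$ has determinant $-1$, so $\Gamma_2=PSU(2,1;\OO_7)$. By Holzapfel's formula (\cite{Ho}, see also \cite[Section 4]{St}), the orbifold Euler characteristic of $\Gamma_2\backslash\HC^2$ is $-L_K(-2)/16$, where $L_K$ is the $L$-function of the quadratic character of $K$. As $L_K(-2)=-16/7$, it equals $1/7$. Both volumes now follow from (\ref{eq-chi}).
\end{proof}

Let $\Lambda_m\subset G_m$ be the subgroup acting trivially on $L_m/6L_m$. It is normal and neat; in particular it is torsion-free and embeds in $\Gamma_m$. Since a nonzero element of $\OO$ has absolute value at least $1$, the mirrors of two unit vectors $e,f$ meet if and only if $f=\pm e$ or $\ip ef=0$. For $\gamma\in\Lambda_m$ we have $\ip{\gamma e}e\equiv1\pmod 6$, so $\gamma Y_e$ meets $Y_e$ only when $\gamma e=e$. Thus the image of $Y_e$ in $\Lambda_m\backslash\HC^m$ is a smooth embedded hypersurface, namely the quotient of $Y_e$ by the stabiliser of $e$. There are finitely many of these hypersurfaces, because $G_m$ is transitive on unit vectors, and they cross orthogonally. Let $\nu$ be the index of $\Lambda_2$ in $\Gamma_2$.

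\begin{lemma}\label{lem-count}
Fix a nonzero class in $L_2/\omega L_2$. The curves in $\Lambda_2\backslash\HC^2$ which are images of mirrors of unit vectors in this class have total volume $\nu/42$.
\end{lemma}

\begin{proof}
The group $\Gamma_2$ is transitive on the mirrors of unit vectors. The stabiliser $H$ of one mirror $Y_f$ acts on $Y_f$ as a copy of $\Gamma_1$, with kernel $\langle s_f\rangle$ of order two. Let $\mu$ be the index of $H\cap\Lambda_2$ in $H$. As $\Lambda_2$ is normal, the mirrors fall into $\nu/\mu$ orbits under $\Lambda_2$. As $\Lambda_2$ is torsion-free, each orbit gives a curve of volume $\frac\mu2\cdot\frac13$, by Lemma \ref{lem-vol}. So all the curves together have volume $\nu/6$.

The class of a unit vector $f$ modulo $\omega$ is nonzero, and it does not change if $f$ is replaced by $-f$ or by an image under $\Lambda_2$. Hence each curve belongs to exactly one of the seven nonzero classes. By Lemma \ref{lem-mod} and the transitivity of $G_2$ on unit vectors, $G_2$ permutes these classes transitively. Each class therefore accounts for one seventh of the total.
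\end{proof}

\begin{proposition}\label{prop-three}
Let $\varphi:L_3\to\OO/\omega\OO$ be an $\OO$-linear map, possibly zero, and let $A$ be its kernel. Then $\GG(A)$ is nonempty and connected. In particular, $\GG(L_3)$ is connected.
\end{proposition}

\begin{proof}
The graph is nonempty by Lemma \ref{lem-mod}. Since $2L_3\subset A$, the group $\Lambda_3$ preserves $A$. Put $X=\Lambda_3\backslash\HC^3$. For a unit vector $e\in A$ let $X_e\subset X$ be the image of $Y_e$, and let $D$ be the sum of the distinct hypersurfaces $X_e$ obtained in this way.

Embed $X$ in projective space by sections of $\LL^k$, as in (A) of Section \ref{sec-vol}. Let $S$ be a general hyperplane section. The hyperplane misses the cusps and is transverse to the $X_e$ and to their intersections. By (B), $S$ is a smooth irreducible projective surface contained in $X$, the map $\pi_1(S)\to\pi_1(X)$ is onto, and each $C_e=S\cap X_e$ is a nonempty smooth irreducible projective curve. Let $E=D\cap S$, the sum of the distinct curves $C_e$.

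We compute the intersection number $E\cdot C_e$ on $S$. Identify $e^\perp\subset L_3$ with $L_2$. The stabiliser of $e$ in $\Lambda_3$ becomes $\Lambda_2$, so $X_e\cong\Lambda_2\backslash\HC^2$ has volume $\nu/21$. The linear form $\ip{\cdot}{e}$ is a section of $\LL^{-1}$ on $\HC^3$ which is invariant under this stabiliser and vanishes to first order along $Y_e$. Its derivative identifies the normal bundle of $X_e$ in $X$ with the restriction of $\LL^{-1}$. The curve $C_e$ has degree $k^2\nu/21$ by (A), and hyperplane sections correspond to $\LL^k$. Hence
$$C_e\cdot C_e=-\deg\LL|_{C_e}=-\frac{k\nu}{21}.$$
The divisor $D-X_e$ cuts out on $X_e$, with multiplicity one, the images of the mirrors of the unit vectors of $L_2\cap A$. The kernel of $\varphi$ on $L_2/\omega L_2\cong\F_2^3$ contains at least three nonzero classes. By Lemma \ref{lem-count} these curves have total volume at least $3\nu/42$. By (A) we get $(E-C_e)\cdot C_e\geq k\nu/14$, and so
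\begin{equation}\label{eq-pos}E\cdot C_e\geq k\nu\left(\frac1{14}-\frac1{21}\right)>0 .\end{equation}

Thus the line bundle of $E$ is ample on $E$, and $E\cdot E>0$. It follows in the usual way that the linear system $|tE|$ on $S$ has no base points for large $t$. Indeed, $H^1(E,tE|_E)=0$ for large $t$, so the maps $H^1(S,(t-1)E)\to H^1(S,tE)$ are onto, and hence are eventually bijective. From then on $H^0(S,tE)\to H^0(E,tE|_E)$ is onto. So for large $t$ there are no base points on $E$, and there are clearly none outside $E$.

The morphism defined by $|tE|$ has two-dimensional image, because $E\cdot E>0$, and the set $E$ is the preimage of a hyperplane. By (C), $E$ is connected and $\pi_1(E)\to\pi_1(S)$ is onto. Therefore $\pi_1(E)\to\pi_1(X)$ is onto, and the preimage of $E$ in the universal cover $\HC^3$ is connected.

This preimage lies in the union of the mirrors of the unit vectors of $A$, and it meets each of them. So that union is connected. The mirrors form a locally finite family of closed sets, so any two of them are joined by a chain of mirrors of unit vectors of $A$, each meeting the next. Distinct mirrors meet only when their unit vectors are orthogonal. Finally, by (\ref{eq-pos}) each vertex $e$ has a neighbour, so $e$ and $-e$ lie in the same component. Hence $\GG(A)$ is connected.
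\end{proof}

\subsection{The case $n\geq4$}\label{sec-high}

Let $n\geq4$, and assume that $\GG(L_m)$ is connected for $2\leq m\leq n-1$. For $n=4$ this holds by Propositions \ref{prop-two} and \ref{prop-three}. In this subsection a \emph{component} always means a connected component of $\GG(L_n)$.

\begin{proposition}\label{prop-descent}
If $w\in L_n$ has level $j\geq0$, then all unit vectors of $w^\perp$ lie in a single component.
\end{proposition}

\begin{proof}
We use induction on $j$. If $j=0$, then $w$ is a vertex and the unit vectors of $w^\perp$ are its neighbours.

Let $j\geq1$, and take $B\cong L_{n-1}$ and $\varphi:B\to\OO/\omega^j\OO$ from Lemma \ref{lem-over}. The vectors of $B$ need not lie in $L_n$, but those in $\ker\varphi=w^\perp$ do. We shall attach to every frame $F$ of $B$ a component $c(F)$ in such a way that

\smallskip
(a) if $e\in F$ lies in $w^\perp$, then $e\in c(F)$;

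(b) if $F$ and $F'$ are adjacent, then $c(F)=c(F')$.

\smallskip\noindent
This is enough. By (b) and Lemma \ref{lem-frames}, $c(F)$ does not depend on $F$. Every unit vector of $w^\perp$ belongs to a frame of $B$, so by (a) it lies in this component. Note that a frame of $B$ has $n-1\geq3$ elements, and that adjacent frames have at least $n-2\geq2$ elements in common.

\medskip
(i) {\bf The case $j=1$.}
Let $F$ be a frame of $B$, and let $f_0\in B$ be a vector of norm $-1$ orthogonal to it. For $T\subset F$ let $B_T$ be the $\OO$-span of $f_0$ and $T$. If $T$ has three elements, then $B_T\cong L_3$, and $B_T\cap w^\perp$ is the kernel of $\varphi$ on $B_T$. By Proposition \ref{prop-three}, the unit vectors of $B_T\cap w^\perp$ lie in one component $c_T$.

Suppose that two triples $T,T'\subset F$ have an element $f$ in common. By Lemma \ref{lem-mod} there is a unit vector in $B_{\{f\}}\cap w^\perp$, so $c_T=c_{T'}$. Any two triples in $F$ both meet some third triple. Hence $c_T$ is the same for all triples $T\subset F$, and we call it $c(F)$.

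Property (a) follows on choosing a triple that contains $e$. For (b), let $F'$ be obtained from $F$ by replacing $f$ with $f'$, and choose distinct $g,h\in F\cap F'$. The triples $\{f,g,h\}\subset F$ and $\{f',g,h\}\subset F'$ give the same lattice $B_T$, namely the orthogonal complement in $B$ of the other vectors of $F\cap F'$. So $c(F)=c(F')$.

\medskip
(ii) {\bf The case $j\geq2$.}
Call a vector of $L_n$ \emph{lower} if it has level $i$ for some $i<j$. If $u$ is lower, then $u^\perp$ contains unit vectors by Lemma \ref{lem-sa}(ii), applied with $v=u$. By induction they lie in one component, which we call $c_u$. If two lower vectors $u,u'$ span a positive definite subspace, then Lemma \ref{lem-sa}(ii) gives a unit vector orthogonal to both, and so $c_u=c_{u'}$.

We claim that, for any two orthogonal unit vectors $g,h$ of $B$, the plane $Kg+Kh$ contains a lower vector. If $\varphi(g)$ is divisible by $\omega$, put $y=\omega^{j-1}g$, and argue in the same way if $\varphi(h)$ is divisible by $\omega$. Otherwise $\varphi(g)$ and $\varphi(h)$ reduce to units of $\OO/\omega^2\OO\cong\Z/4\Z$, that is, to $\pm1$. Then $\varphi(g+\varepsilon h)$ is divisible by $\omega^2$ for a suitable sign $\varepsilon$, and we put $y=\omega^{j-2}(g+\varepsilon h)$. In every case
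$$\varphi(y)=0,\qquad \ip yy=2^{j-1}.$$
So $y\in L_n$. It is an $\OO$-multiple of a primitive vector, whose norm is a positive divisor of $2^{j-1}$. This proves the claim.

Now let $F$ be a frame of $B$. By the claim its $K$-span contains a lower vector $u$. This span is positive definite, so $c_u$ is the same for all such $u$, and we call it $c(F)$. If $e\in F$ lies in $w^\perp$, then $e$ is itself a lower vector, of level $0$. Thus $c(F)=c_e$, which contains the neighbours of $e$ and hence contains $e$. This proves (a). Adjacent frames have two vectors $g,h$ in common, and a lower vector in $Kg+Kh$ lies in the span of both frames. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-conn}]
The cases $n=2,3$ are Propositions \ref{prop-two} and \ref{prop-three}. Let $n\geq4$, assume the theorem in smaller dimensions, and let $e,e'$ be any two unit vectors of $L_n$. By Lemma \ref{lem-sa}(i), both are orthogonal to a vector $w$ of some level $j$. By Proposition \ref{prop-descent} they lie in the same component.
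\end{proof}

\end{document}
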